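\documentclass[a4paper,10pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{defin}{\bf Definition}[subsection]
\newtheorem{theo}[defin]{\bf Theorem}
\newtheorem{prop}[defin]{\bf Proposition}
\newtheorem{lem}[defin]{\bf Lemma}
\newtheorem{cor}[defin]{\bf Corollary}
\newtheorem{rem}[defin]{\bf Remark}
\newtheorem{ex}[defin]{\bf Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\pd}{\partial}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
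\newcommand{\lc}{\mathsf{c}}
\newcommand{\ld}{\mathsf{d}}
\newcommand{\lt}{\mathsf{t}}
\newcommand{\lz}{\mathsf{z}}
\newcommand{\lr}{\mathsf{r}}

\title[Polynomial first integrals]{Polynomial first integrals:
reflection groups and undecidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm decides whether a polynomial vector field with
rational coefficients has a nonconstant polynomial first integral.
The problem is undecidable already in one fixed pencil of homogeneous
vector fields, although their orbits and their rational first integrals
are explicitly known. We also treat holomorphic and formal first integrals,
the separation of variables in a prime ideal, and the intersection of two
subalgebras of a polynomial ring. Algorithms for these problems were
known in bounded degree and for special classes of inputs.
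\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

The search for algebraic first integrals of a polynomial differential
system began with Darboux \cite{darboux} and Poincar\'e \cite{poincare}.
The simplest first integrals of a vector field $\delta$ are the nonconstant
polynomials $F$ such that $\delta F=0$. Together with the scalars they form
the ring of constants of $\delta$, which is the subject of Nowicki's
monograph \cite{nowicki-book}. Those of a given degree are found by linear
algebra, so the only difficulty is to know when to stop looking.
Moulin Ollagnier \cite{mo} overcame it for the Lotka--Volterra system in
three variables, and Ferragut, Galindo and Monserrat \cite{fgm} for a class
of first integrals in the plane.

Can one decide whether an arbitrary polynomial vector field has a polynomial
first integral? To our knowledge this question has remained open. We shall
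answer it in the negative, even when the dimension and the degree are fixed
and the vector field moves along a fixed line.

Undecidable problems about differential equations are not new. Denef and
Lipshitz \cite{dl} derived several of them from Hilbert's tenth problem, by
making the exponents of a solution satisfy a Diophantine equation.
This device does not apply directly here. A product of first integrals is
again a first integral, so their leading exponents form a semigroup. A
computation therefore has to be hidden in a convex condition.

To see how convexity comes in, consider first a diagonal vector field
\[\delta=a_1x_1\pd_1+\cdots+a_Nx_N\pd_N,\qquad a\in\Q^N.\]
We have $\delta x^\nu=(a\cdot\nu)x^\nu$. Hence $\delta$ has a polynomial
first integral if and only if the subspace
\[\Lambda=\{\nu\in\Q^N \mid a\cdot\nu=0\}\]
contains a nonzero point of the cone $\R_{\ge0}^N$. This is decided by linear
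programming. The case $a=(2,-3)$ is drawn in Figure \ref{fig:diag}.

\begin{figure}[htb]
\begin{center}
\setlength{\unitlength}{1mm}
\begin{picture}(70,48)
\put(10,8){\vector(1,0){48}} \put(59,7){$\nu_1$}
\put(10,8){\vector(0,1){36}} \put(8,45){$\nu_2$}
\multiput(10,8)(10,0){5}{\circle*{1}}
\multiput(10,18)(10,0){5}{\circle*{1}}
\multiput(10,28)(10,0){5}{\circle*{1}}
\multiput(10,38)(10,0){5}{\circle*{1}}
\put(1,2){\line(3,2){56}} \put(58,39){$\Lambda$}
\put(40,28){\circle{3}} \put(41,23){$x_1^3x_2^2$}
\put(10,4){$0$}
\end{picture}
\end{center}
\caption{A first integral of $2x_1\pd_1-3x_2\pd_2$}
\label{fig:diag}
\end{figure}

Which cones can take the place of $\R_{\ge0}^N$? Our vector fields will
still be diagonal, but only after a birational change of coordinates and a
change of time. Such changes do not affect the rational first integrals.
They do affect the cone, as one sees already in the plane.

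\begin{ex}\rm
The substitution $x_2\mapsto 1/x_2$ turns $x_1\pd_1+x_2\pd_2$ into
$x_1\pd_1-x_2\pd_2$. The second vector field has the first integral $x_1x_2$.
The first one has no polynomial first integral.
\end{ex}

We shall obtain cones made of infinitely many polyhedral chambers, permuted
by a reflection group. The boundary of such a cone contains a Cantor set of
rays, which are coded by infinite words. We arrange that the subspace
$\Lambda$ aims at the ray whose code is the history of a computation. If the
computation stops, $\Lambda$ enters a chamber and there is a first integral.
If it does not stop, $\Lambda$ only touches the cone along an irrational ray
and there is none.

We end this introduction with two applications to computer algebra.
Buchacher, Kauers and Pogudin \cite{bkp} and Buchacher and Kauers \cite{bk}
studied the problem of finding the polynomials $F(x)-G(x')$ in an ideal of
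$\Q[x,x']$. They solved it in two variables, for principal ideals and for
ideals of dimension zero. We shall see that it cannot be solved in general,
even for prime ideals. The same is true for the problem of intersecting two
finitely generated subalgebras of a polynomial ring.

\section{Notation and statement of the results}

A \emph{vector field} is a derivation $\delta=\sum a_i\pd_i$ of
$\Q[x]=\Q[x_1,\ldots,x_N]$. It is \emph{homogeneous of degree $d$} if all
the $a_i$ are forms of degree $d$. A \emph{first integral} is a nonconstant
function $F$ with $\delta F=0$. This condition is linear in $F$, so there is
a first integral in $\C[x]$ if and only if there is one in $\Q[x]$.

A recursively enumerable set is \emph{complete} if every recursively
enumerable set is its preimage under a computable map. Membership in a
complete set is undecidable. Our only input from computability theory is the
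following theorem, which is proved by simulating a universal register
machine.

\begin{theo}[Conway \cite{conway}]\label{theo:conway}
There is a finite list of positive rational numbers with the following
property. Replace an integer $n\ge1$ by $fn$, where $f$ is the first member
of the list such that $fn$ is an integer, and repeat as long as such an $f$
exists. Then the set $\HH$ of the integers $n\ge1$ for which this iteration
stops is complete.
\end{theo}

We fix such a list once and for all. Next we introduce the reflection groups
that we shall use.

\begin{defin}\rm
A \emph{reflection datum} consists of a finite dimensional $\Q$-vector space
$V$, a symmetric bilinear form $\la\ ,\ \ra$ and a linear form $\lambda$ on
$V$, and vectors $v_1,\ldots,v_r$ with $r\ge2$, such that
\[\la v_i,v_i\ra=1,\qquad \lambda(v_i)\ge1,\qquad
m_{ij}:=-\la v_i,v_j\ra\in\Z_{\ge1}\quad (i\ne j).\]
\end{defin}

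For such a datum we put $c_i(p)=-\la p,v_i\ra$ and $s_i(p)=p+2c_i(p)v_i$.
The reflections $s_i$ generate a group $W$ of isometries of $V$. The
\emph{chamber} is the polyhedral cone
\[\CC=\{p\in V\otimes\R \mid \lambda(p)\ge0,\ c_i(p)\ge0
\textrm{ for all } i\}.\]
If $m_{ij}=1$ then $v_i+v_j\in\CC$. The vectors $w(v_i+v_j)$ with $m_{ij}=1$
and $w\in W$ are called the \emph{cusp vectors}.

\medskip
\noindent
{\bf Note.}
\begin{itemize}
\item
Derksen \cite{derksen} turned Nagata's counterexample to Hilbert's
fourteenth problem into a vector field whose ring of constants is not
finitely generated. Nowicki \cite{nowicki} characterized the subrings which
are rings of constants. Our passage from a subfield to a single vector field
follows their idea.
\item
Lins Neto \cite{linsneto} found pencils of plane foliations in which the
degree of the rational first integrals is unbounded. In his examples the
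integrable members are explicitly known.
\item
Mukai \cite{mukai} used infinite reflection groups to study rings of
invariants. Cantat and Oguiso \cite{co}, and then Y\'a\~nez \cite{yanez},
described cones of divisors by means of the involutions of double covers.
We use involutions of this kind, on a variant of the space of orthogonal
representations of a graph of Lov\'asz, Saks and Schrijver \cite{lss}.
\item
Dube \cite{dube} proved that one cannot decide whether the attractor of an
iterated function system meets a segment. Because of convexity, our
attractor has to lie on a decreasing curve. The link between monotone curves
and convex cones of $2\times2$ matrices is due to Mess \cite{mess}.
\end{itemize}

\medskip
Our results are the following.
\begin{itemize}
\item[(A)]
There are two homogeneous vector fields $\delta_0,\delta_1$ of the same
degree such that the set of $t\in\Q$ for which $\delta_0+t\delta_1$ has a
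polynomial first integral is complete (Theorem \ref{theo:main}).
\item[(B)]
The same holds for holomorphic and for formal first integrals at the origin.
The least degree of a polynomial first integral is not bounded by any
computable function of $t$ (Corollary \ref{cor:formal}).
\item[(C)]
The existence of a polynomial first integral remains undecidable for vector
fields in $N$ variables which are given together with $N-1$ independent
rational first integrals (Corollary \ref{cor:integrable}).
\item[(D)]
One cannot decide whether a prime ideal of $\Q[x,x']$ contains a nonzero
polynomial $F(x)-G(x')$ (Corollary \ref{cor:separate}).
\item[(E)]
One cannot decide whether two finitely generated subalgebras of a polynomial
ring have a nonconstant element in common (Corollary \ref{cor:intersect}).
\end{itemize}

Sections 2 and 3 are independent of each other, apart from Lemma
\ref{lem:ascent}. In section 2 we attach a graded ring of polynomials to
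reflection data. In section 3 we build a datum which follows Conway's
iteration. The two constructions are put together in section 4, where we
prove (A). Section 5 contains (B) to (E).

\section{Reflection groups control the degrees of a graded ring}

This section is devoted to the following theorem.

\begin{theo}\label{theo:ring}
Let $V$ and $V'$ be two reflection data. There exist a polynomial ring $P$
over $\Q$, graded by a lattice $\Gamma=\Z^\rho$ in such a way that the
variables are homogeneous, polynomials $f_1,\ldots,f_l,y_1,\ldots,y_k\in P$,
and a linear map $D:V\times V'\to\Gamma\otimes\Q$, with the following
properties.
\begin{itemize}
\item[(1)]
The $f_i$ and $y_j$ are algebraically independent and generate the fraction
field of $P$. They are homogeneous for $\Gamma$ and for the total degree.
\item[(2)]
The ring $R=P\cap\Q(f_1,\ldots,f_l)$ is $\Gamma$-graded and $R_0=\Q$. The
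numbers $c_i(p)$ and $c'_i(p')$ are among the coordinates of $D(p,p')$.
\item[(3)]
If $p\in V\cap W\CC$ and $p'\in V'\cap W'\CC'$, then $R_{nD(p,p')}\ne0$ for
some integer $n\ge1$.
\item[(4)]
If $D(p,p')\in\Gamma$ and $R_{D(p,p')}\ne0$, then $\la p,\beta\ra\le0$ for
every cusp vector $\beta$ of $V$, and the same holds for $p'$ in $V'$.
\end{itemize}
\end{theo}

Until subsection \ref{subsec:proofring} we work with one datum $V$.
Varieties are defined over $\Q$, and their points are complex points.

\subsection{A variety with one involution for each reflection}

Consider the graph with vertices $1,\ldots,r$ and with $m_{ij}$ edges
between $i$ and $j$. At each vertex $i$ for which $\sum_{j\ne i}m_{ij}$ is
odd, add an edge whose only end is $i$. We write $i\in e$ if $i$ is an end
of the edge $e$. The number $d_i$ of edges at $i$ is now even and at least
$2$. Put $d_i+2=2n_i$ and
\[E_i=\C^{n_i}\times\C^{n_i},\qquad q_i(\xi,\eta)=\xi\cdot\eta,\qquad
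E_e=\bigotimes_{i\in e}E_i.\]
Here and below the dot is the standard bilinear product.

Let $\hat X$ be the set of families of \emph{nonzero} vectors $z_i\in E_i$
and $b_e\in E_e$ such that
\[q_i(z_i)=0,\qquad b_e\cdot z_e=0,\qquad\textrm{where }
z_e=\bigotimes_{i\in e}z_i.\]
Let $X$ be the corresponding subvariety of
$\prod\mathbb{P}(E_i)\times\prod\mathbb{P}(E_e)$. It is a fibre product of
projective bundles over the product of the smooth quadrics $Q_i=\{q_i=0\}$.
Hence it is smooth, projective and irreducible.

Let $\Gamma_V$ be the free abelian group on symbols $H_i$ and $G_e$, which
stand for the hyperplane classes of the factors. The map $\hat X\to X$ is a
torsor under the torus with character lattice $\Gamma_V$, so
\begin{equation}\label{eq:cox}
\OO(\hat X)=\bigoplus_{g\in\Gamma_V}H^0(X,g).
\end{equation}
We denote by $c_i(g)$ the coefficient of $H_i$ in $g$, and we put
\[\alpha_i=-H_i+\sum_{j\ne i}m_{ij}H_j+\sum_{e\ni i}G_e,\qquad
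\sigma_i(g)=g+2c_i(g)\alpha_i.\]

\begin{lem}\label{lem:invol}
For every $g\in\Gamma_V$ we have $H^0(X,g)\simeq H^0(X,\sigma_i(g))$.
\end{lem}

\begin{proof}
Fix $i$. For each edge $e\ni i$, write $b_e\cdot z_e=\ell_e(z_i)$, where the
linear form $\ell_e$ on $E_i$ does not depend on $z_i$. Let $U\subset X$ be
the open set where these $d_i$ forms are independent and where the line that
they cut out in $\mathbb{P}(E_i)$ is not contained in $Q_i$.

We claim that $X\smallsetminus U$ has codimension at least $2$. Fix all the
$z_j$. The map $b_e\mapsto\ell_e$ is a linear surjection from $z_e^\perp$
onto $(E_i/\C z_i)^*$, a space of dimension $d_i+1$. The matrices of size
$d_i\times(d_i+1)$ and of rank less than $d_i$ have codimension $2$. The other
matrices fibre over the space $\mathbb{P}^{d_i}$ of lines through $z_i$. In
this space, the lines contained in $Q_i$ form a quadric of dimension
$d_i-2$. The claim follows.

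At a point of $U$ the line meets $Q_i$ in $z_i$ and in a second point, which
may equal $z_i$. Replacing $z_i$ by the second point defines an involution
$\iota$ of $U$. Let us compute $\iota^*H_i$. The common kernel of the
$\ell_e$ is a bundle $\mathcal{K}$ of rank $2$ on $U$. Its determinant has
class $-(\alpha_i+H_i)$, and it contains $\OO(-H_i)$. So the quotient
$\mathcal{N}$ has class $-\alpha_i$. If $z_i,y$ is a basis of a fibre of
$\mathcal{K}$, the second point is represented by the nonzero vector
\[q_i(y)\,z_i-q_i(z_i,y)\,y,\qquad\textrm{where }
q_i(z_i,y)=q_i(z_i+y)-q_i(y).\]
This vector is linear in $z_i$, quadratic in $y$, and unchanged when we add
a multiple of $z_i$ to $y$. It therefore embeds
$\OO(-H_i)\otimes\mathcal{N}^{\otimes2}$ as a subbundle of
$E_i\otimes\OO_U$. This shows that $\iota$ is a morphism and that
$\iota^*H_i=H_i+2\alpha_i$. The other generators of $\Gamma_V$ are fixed by
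$\iota^*$, so $\iota^*g=\sigma_i(g)$ on $U$. By the claim, sections of line
bundles extend uniquely from $U$ to $X$.
\end{proof}

\subsection{Back to the reflection group}

\begin{lem}\label{lem:ascent}
Let $p_0\in\CC$ and $p_k=s_{i_k}(p_{k-1})$, where consecutive indices $i_k$
are distinct. Then $c_{i_k}(p_{k-1})\ge0$ for all $k$. In particular
$\lambda(wp)\ge\lambda(p)$ for $p\in\CC$ and $w\in W$, and $\lambda$ is
positive on the cusp vectors.
\end{lem}

\begin{proof}
We show by induction that $p_k$ satisfies $c_j\ge0$ for $j\ne i_k$, and
$c_j+c_{j'}\ge0$ for all $j\ne j'$. For $p_0$ all the $c_j$ are
nonnegative. Let $i=i_{k+1}$, so that $c_i\ge0$ at $p_k$. The reflection
$s_i$ replaces $c_i$ by $-c_i$. For $j\ne i$ it replaces $c_j$ by
\[c_j+2m_{ij}c_i\ge(c_j+c_i)+c_i\ge c_i.\]
This gives both properties for $p_{k+1}$. The assertions on $\lambda$ follow
from $\lambda(v_i)>0$.
\end{proof}

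Call $g\in\Gamma_V\otimes\Q$ \emph{effective} if some positive multiple of it
lies in $\Gamma_V$ and has a nonzero section. The effective elements are
stable under sums and under the $\sigma_i$, and they include the $H_i$ and
the $G_e$. For $p\in V$ put
\[D_V(p)=\sum_ic_i(p)H_i+\lambda(p)\sum_eG_e.\]

\begin{prop}\label{prop:effective}
Let $p\in V$.
\begin{itemize}
\item[(1)] If $p\in W\CC$ then $D_V(p)$ is effective.
\item[(2)] If $D_V(p)$ is effective then $\la p,\beta\ra\le0$ for every cusp
vector $\beta$.
\end{itemize}
\end{prop}

\begin{proof}
(1) This is clear for $p\in\CC$. Since $\lambda(v_i)\ge1$, the difference
$D_V(v_i)-\alpha_i$ is a nonnegative combination of the $G_e$. We have
\[D_V(s_ip)=\sigma_i(D_V(p))+2c_i(p)\big(D_V(v_i)-\alpha_i\big).\]
So if $D_V(p)$ is effective and $c_i(p)\ge0$, then $D_V(s_ip)$ is effective.
We conclude by Lemma \ref{lem:ascent}.

(2) Let $g$ be effective and $m_{ij}=1$. We first show that
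$c=c_i(g)+c_j(g)$ is nonnegative. The map $\sigma_j\sigma_i$ preserves
$c_i+c_j$, adds $2c$ to $c_i(g)$, and satisfies
\[\sigma_j\sigma_i(g)=g+2c_i(g)(\alpha_i+\alpha_j)+2c\,\alpha_j.\]
Hence
\[(\sigma_j\sigma_i)^n(g)=2cn^2(\alpha_i+\alpha_j)+O(n).\]
Take degrees with respect to an ample class. The left hand side has
nonnegative degree. The class $\alpha_i+\alpha_j$ has positive degree,
because it is a nonzero nonnegative combination of the generators. Thus
$c\ge0$.

Now let $w\in W$. Since $c_k(\alpha_h)=c_k(v_h)$ for all $k$ and $h$, a
product of the maps $\sigma_h$ sends $D_V(p)$ to an effective element $g$ with
$c_k(g)=c_k(w^{-1}p)$ for all $k$. Therefore
$\la p,w(v_i+v_j)\ra=-c_i(g)-c_j(g)\le0$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:ring}}\label{subsec:proofring}

We parametrize $\hat X$ by an affine space $\mathbb{A}$. Its coordinates are
a scalar $\theta_i$, a vector $\xi_i\in\C^{n_i}$ and a skew-symmetric matrix
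$A_i$ of size $n_i$ for each vertex, and a skew-symmetric matrix $A_e$ of
size $\dim E_e$ for each edge. Put
\begin{equation}\label{eq:param}
z_i=(\theta_i\xi_i,\ A_i\xi_i),\qquad b_e=A_ez_e.
\end{equation}
We give the degree $H_i$ to $\xi_i$, the degree $0$ to $\theta_i$ and $A_i$,
and the degree $G_e-\sum_{i\in e}H_i$ to $A_e$. The coordinates of $z_i$ and
$b_e$ then have degrees $H_i$ and $G_e$. They are also homogeneous for the
total degree.

Recall that for a vector $\xi\ne0$, the vectors $A\xi$ with $A$
skew-symmetric fill the hyperplane $\xi^\perp$. Let $\mathbb{A}^\circ$ be the
open set where all the $z_i$ and $b_e$ are nonzero. We have $z_i=0$ only if
$\xi_i=0$, or if $\theta_i=0$ and $A_i\xi_i=0$. Since $n_i\ge2$, both loci
have codimension at least $2$. Where $z_e\ne0$, the locus $b_e=0$ has
codimension $\dim E_e-1\ge3$. So $\mathbb{A}\smallsetminus\mathbb{A}^\circ$
has codimension at least $2$.

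The map $\phi:\mathbb{A}^\circ\to\hat X$ given by (\ref{eq:param}) is
surjective. Indeed, an isotropic vector $(\xi,\eta)$ with $\xi\ne0$ is
reached with $\theta_i=1$. A vector $(0,\eta)$ is reached with $\theta_i=0$
and any nonzero $\xi_i\in\eta^\perp$. The $A_e$ can then be chosen to give
the required $b_e$.

As polynomials $f$ we take the coordinates of $\theta_i\xi_i$, and all the
coordinates except the first of $A_i\xi_i$ and of $b_e$. The omitted
coordinates are determined by the equations of $\hat X$, so the $f$ generate
the function field of $\hat X$. As polynomials $y$ we take the $\theta_i$,
and the entries of $A_i$ and $A_e$ with indices $2\le a<b$. From $f$ and $y$
we recover rationally $\xi_i$, then the first column of $A_i$, and then the
first column of $A_e$. The number of the $f$ and $y$ is $\dim\mathbb{A}$, so
they are algebraically independent.

Now we do all this for both $V$ and $V'$ and take products, keeping the
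notation $\hat X$, $\mathbb{A}$, $\phi$. We put $P=\OO(\mathbb{A})$,
$\Gamma=\Gamma_V\times\Gamma_{V'}$ and $D=D_V\times D_{V'}$. Property (1)
has just been proved.

We claim that $R=\OO(\hat X)$. A regular function on $\hat X$ pulls back to a
regular function on $\mathbb{A}^\circ$, that is, to a polynomial. Conversely,
let $F$ be a rational function on $\hat X$ which is not regular. As $\hat X$
is smooth, there is a point at which $1/F$ is regular and vanishes. This
point has a preimage under $\phi$, so $\phi^*F$ is not a polynomial.

Properties (2), (3) and (4) now follow from (\ref{eq:cox}), the K\"unneth
formula and Proposition \ref{prop:effective}. \qed

\section{A reflection group in dimension four follows Conway's iteration}

In this section $V$ is the space of $2\times2$ rational matrices. We write
$\bar p$ for the adjugate of $p$, and we put
\[\la p,p'\ra=\tfrac12\tr(\bar pp'),\qquad \lambda(p)=p_{21},\qquad
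\pi(x,y)=\begin{pmatrix}x&-xy\\1&-y\end{pmatrix}.\]
Thus $\la p,p\ra=\det p$, and the form is invariant under left and right
multiplication by $SL_2$. We are going to prove the following.

\begin{theo}\label{theo:machine}
There exist a reflection datum on $V$ with these forms, and a matrix
$\Theta\in SL_2(\Z)$ of trace greater than $2$, with the following property.
For every $n\ge1$ there is an irrational real number $y$ such that:
\begin{itemize}
\item[(1)] if $n\in\HH$, then $\Theta^n\pi(y,y)$ is an interior point of
$w\CC$ for some $w\in W$;
\item[(2)] if $n\notin\HH$, then $\Theta^n\pi(y,y)$ is a limit of positive
multiples of cusp vectors.
\end{itemize}
\end{theo}

\subsection{Words and intervals}

We write $M\cdot x$ for the action of $M\in SL_2(\R)$ on $\R\cup\{\infty\}$,
and we put $j(M,x)=M_{21}x+M_{22}$. Direct computation gives
\begin{gather}
2\la\pi(x,y),\pi(x',y')\ra=(x-x')(y-y'),\qquad 2\la\pi(x,y),1\ra=x-y,
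\label{eq:pairing}\\
M\pi(x,y)M'^{-1}=j(M,x)\,j(M',y)\,\pi(M\cdot x,M'\cdot y),\label{eq:equiv}
\end{gather}
whenever the points involved are finite.

\emph{Letters} are even integers $a\ge0$. To a letter $a$ we attach
\[T_a=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
\gamma_a=T_a(1+12E)T_a^{-1},\qquad\textrm{where }
E=\pi(0,0)=\begin{pmatrix}0&0\\1&0\end{pmatrix},\]
and the sets
\[I_a=[a-\tfrac1{11},a+\tfrac1{11}],\qquad
\Omega_a=\{x\in\R \mid |x-a|\ge1\}\cup\{\infty\}.\]
We have $I_a\subset\Omega_b$ for $a\ne b$, and
\begin{equation}\label{eq:gamma}
\frac1{\gamma_a^k\cdot x-a}=\frac1{x-a}+12k,\qquad
j(\gamma_a^k,x)=1+12k(x-a).
\end{equation}
So for $k\ne0$ the matrix $\gamma_a^k$ maps $\Omega_a$ onto a compact
subinterval of $I_a$, and $|j(\gamma_a^k,x)|\ge11$ on $\Omega_a\cap\R$.

A \emph{word} is a finite or infinite sequence of \emph{syllables}
$a_1^{k_1}a_2^{k_2}\cdots$ with $k_i\in\Z\smallsetminus\{0\}$ and
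$a_i\ne a_{i+1}$. Prefixes always consist of whole syllables. The finite
words form a free group, and we let a finite word act as the matrix
$\gamma_{a_1}^{k_1}\gamma_{a_2}^{k_2}\cdots$. If $u$ is a nonempty finite
word with last letter $a$, we put $I(u)=u\cdot\Omega_a$.

\begin{lem}\label{lem:words}
\begin{itemize}
\item[(1)] If $b$ is the first letter of $u$, then $I(u)$ is a compact
subinterval of $I_b$.
\item[(2)] Let $\omega$ be an infinite word. The intervals $I(u)$, where $u$
runs over the prefixes of $\omega$, decrease to a single point $[\omega]$.
This point is irrational.
\end{itemize}
\end{lem}

\begin{proof}
Statement (1) and the inclusions in (2) follow by induction from the remarks
above. The derivative of $x\mapsto M\cdot x$ is $j(M,x)^{-2}$, so $I(u)$ has
length at most $121^{1-s}$ if $u$ has $s$ syllables. Write
$\omega=a^k\omega'$, so that $[\omega]=\gamma_a^k\cdot[\omega']$. If
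$[\omega]$ were rational, then $[\omega']$ would be rational, with a
denominator smaller by the factor $|j(\gamma_a^k,[\omega'])|\ge11$. This
cannot be repeated indefinitely.
\end{proof}

\subsection{From rewriting rules to reflections}

A \emph{mark} is a pair $(u,a)$, where $u$ is a finite word which does not
end with the letter $a$. Its \emph{interval} is $u\cdot I_a$, a compact
interval of $\R$. Two marks $(u,a)$ and $(u_1,a_1)$ are \emph{separated} if
the reduced form of $u^{-1}u_1$ does not begin with the letter $a$, does not
end with the letter $a_1$, and is nonempty in case $a=a_1$. By Lemma
\ref{lem:words} we then have
\begin{equation}\label{eq:separated}
u^{-1}u_1\cdot I_{a_1}\subset\Omega_a\cap\R,\qquad
u^{-1}u_1\cdot\infty\in\Omega_a.
\end{equation}
In particular, separated marks have disjoint intervals.

A \emph{rule} $(u,a;u',b)$ consists of a left mark $(u,a)$ and a right mark
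$(u',b)$. Its \emph{box} is the product of their intervals. A finite set of
rules is \emph{decreasing} if, for any two of them, the left marks are
separated, the right marks are separated, and the two left intervals lie in
the order opposite to that of the two right intervals.

Given a rule, put $M=uT_a$ and $M'=u'T_b$. The point
$M^{-1}\cdot\infty=-M_{22}/M_{21}$ lies in $\Omega_0$. So
$|M_{21}|\le|M_{22}|$ and $M_{22}\ne0$, and likewise for $M'$. Let
$\varepsilon$ be the sign of $M_{22}M'_{22}$. We attach to the rule the two
vectors
\[v^\pm=\varepsilon\,M(6E\pm1)M'^{-1}\in SL_2(\Z).\]

\begin{prop}\label{prop:rules}
The vectors $v^\pm$ of a nonempty decreasing set of rules form a reflection
datum. For each rule $(u,a;u',b)$ of the set we have the following.
\begin{itemize}
\item[(1)] The sum $v^++v^-$ is a cusp vector, and it is a positive multiple
of $\pi(u\cdot a,u'\cdot b)$.
\item[(2)] The product of the reflections in $v^+$ and $v^-$ is the map
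$p\mapsto\alpha p\beta^{-1}$, where $\alpha=u\gamma_au^{-1}$ and
$\beta=u'\gamma_b^{-1}u'^{-1}$.
\item[(3)] If $(x,y)$ lies in the box of another rule of the set, then
$\la\pi(x,y),v^\pm\ra<0$.
\end{itemize}
\end{prop}

\begin{proof}
We have $\la E,E\ra=\la E,1\ra=0$. Hence $\la v^\pm,v^\pm\ra=1$ and
$\la v^+,v^-\ra=-1$. By (\ref{eq:equiv}),
\[\varepsilon MEM'^{-1}=|M_{22}M'_{22}|\ \pi(u\cdot a,u'\cdot b).\]
This gives (1). Moreover $(MM'^{-1})_{21}=M_{21}M'_{22}-M_{22}M'_{21}$, so
$\lambda(v^\pm)\ge(6-2)|M_{22}M'_{22}|\ge1$.

Let $v$ be a vector of our rule, and $v_1$ a vector of another rule, with
matrices $M_1$ and $M_1'$. Both vectors are congruent to the identity
modulo $2$, so $\la v,v_1\ra$ is an integer. We must show that it is
negative. Put $Z=M^{-1}M_1$ and $Z'=M'^{-1}M_1'$. By (\ref{eq:separated}),
the three points
\[Z\cdot0=Z_{12}/Z_{22},\qquad Z^{-1}\cdot0=-Z_{12}/Z_{11},\qquad
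Z\cdot\infty=Z_{11}/Z_{21}\]
lie in $\Omega_0$. So $Z_{12}$ has the largest absolute value among the
entries of $Z$. The same holds for $Z'$. Put $\mu=|Z_{12}Z'_{12}|>0$. We have
\[2\la v,v_1\ra=\varepsilon\varepsilon_1\,
\tr\big((-6E\pm1)\,Z\,(6E\pm1)\,Z'^{-1}\big),\]
where the two signs are independent. The term which contains $E$ twice has
absolute value $36\mu$. It is a positive multiple of the pairing of the cusp
vectors of the two rules. This pairing is negative by (\ref{eq:pairing}),
since the set is decreasing. The three other terms are bounded by $12\mu$,
$12\mu$ and $4\mu$. Hence $\la v,v_1\ra<0$, and we have a reflection datum.

The reflection in a vector $v$ of determinant $1$ is $p\mapsto-v\bar pv$. So
the product in (2) is $p\mapsto v^+\overline{v^-}\,p\,\overline{v^-}v^+$. It
remains to note that
\[v^+\overline{v^-}=-M(1+12E)M^{-1},\qquad
\overline{v^-}v^+=-M'(1+12E)M'^{-1}.\]

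For (3), put $\tilde x=M^{-1}\cdot x$ and $\tilde y=M'^{-1}\cdot y$. By
(\ref{eq:separated}) these are real numbers of absolute value at least $1$.
By (\ref{eq:pairing}) and (\ref{eq:equiv}), the two numbers
$\la\pi(x,y),v^\pm\ra$ are equal, up to a common nonzero factor, to
$6\tilde x\tilde y\pm(\tilde x-\tilde y)$. They are therefore nonzero and of
the same sign. Their sum is negative by (1) and (\ref{eq:pairing}).
\end{proof}

\subsection{Back to Conway's iteration}

We first rewrite the iteration as a machine which reads its own output. Let
$m\ge2$ be a common multiple of the denominators in Conway's list. The
residue $q$ of $n$ modulo $m$ determines whether the iteration stops at $n$.
If it does, we call $q$ a \emph{stopping} residue. If it does not, $q$
determines the fraction $\mu_q/\nu_q$ which is used. We write it in lowest
terms, so that $\nu_q$ divides $m$ and $n$.

The states of the machine are the residues $q\in\{0,\ldots,m-1\}$. Its
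symbols are $\sA$, $\sB$, and one symbol $\sC_h$ for each residue $h$ which
is not stopping. When it reads a symbol $S$ in the state $q$, it writes the
string $\out(q,S)$ and adds $\sh(S)$ to the state modulo $m$, as follows.

\begin{center}
\begin{tabular}{|c|c|l|}
\hline
$S$ & $\sh(S)$ & $\out(q,S)$\\ \hline
$\sA$ & $1$ & $\sB$\\ \hline
$\sB$ & $0$ & $\sC_q$ if $q$ is not stopping, empty otherwise\\ \hline
$\sC_h$ & $-1$ & $\sA^{\mu_h}$ if $\nu_h$ divides $q$, empty otherwise\\ \hline
\end{tabular}
\end{center}

Put $Y_0=\sA^n$. Starting in the state $0$, the machine reads
$Y_0Y_1Y_2\cdots$, where $Y_{k+1}$ is what it writes while reading $Y_k$.
Let $h$ be the residue of $n$. Then $Y_1=\sB^n$, and this string is read in
the state $h$. If $h$ is not stopping, then $Y_2=\sC_h^n$. This string is read
in the states $n,n-1,\ldots,1$ modulo $m$, of which $n/\nu_h$ are divisible by
$\nu_h$. So $Y_3=\sA^{n\mu_h/\nu_h}$, and the state is $0$ again. By
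induction,
\begin{equation}\label{eq:stop}
n\in\HH\iff\textrm{the symbol $\sB$ is at some time read in a stopping state.}
\end{equation}

We now translate the machine into rules. Choose distinct letters
\[\lz=0,\quad \lc,\quad \ld,\quad \lt_0,\ldots,\lt_m,\quad
\textrm{and } S',S'' \textrm{ for each symbol } S,\]
with $\sA'<\lt_0$. From now on only these letters are used. In the Cayley
graph of the free group on them, consider the finite subtree with vertices
\[\lt_0^{-1},\qquad o_q=\lt_0^{-1}\lt_q\quad(0\le q\le m),\qquad
o_q\lc\quad(0\le q<m).\]
It contains $o_0=1$. A \emph{loop} is a pair $(u,a)$ such that $u$ is a
vertex and neither $ua$ nor $ua^{-1}$ is a vertex. Every loop is a mark.
Distinct loops $(u,a)$ and $(u_1,a_1)$ are separated, because $u^{-1}u_1$ is
the label of the path from $u$ to $u_1$ in the tree.

A word is read syllable by syllable, starting at $o_0$. Suppose that we are
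at the vertex $u$ and meet the syllable $a^k$. If $(u,a)$ is a loop, we stay
at $u$ and say that the syllable \emph{uses} this loop. If $ua^k$ is a vertex,
we move there. The word is \emph{readable} if one of these two cases occurs
at every step.

Let $i\ne i'$. The word $\lt_i^{-1}\lt_{i'}$ leads from $o_i$ to $o_{i'}$,
and it only uses loops at $o_q$ for $q\ne i,i'$. Hence
\[\lr=(\lt_{m-1}^{-1}\lt_m)(\lt_{m-2}^{-1}\lt_{m-1})\cdots
(\lt_0^{-1}\lt_1)(\lt_m^{-1}\lt_0)\]
leads from $o_q$ to $o_{q+1}$ for $q<m-1$, and from $o_{m-1}$ to $o_0$. The
word $\lr^{-1}$ leads back. We define the \emph{code} of a symbol by
\[\kappa(S)=S'^{-1}S''\,\lr^{\sh(S)},\]
and the code of a string by concatenation. Adjacent letters in a code are
distinct, and the letters $\lz$, $\lc$, $\ld$ do not occur in it.

Number the loops $(u_1,a_1),(u_2,a_2),\ldots$ in the increasing order of
their intervals. We complete the $i$-th loop to a rule, with right mark
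$(u_i',b_i)=(\lz^ig_i,b_i)$, where
\[(g_i,b_i)=
\begin{cases}
(\kappa(\out(q,S)),\ \lc) & \textrm{if } (u_i,a_i)=(o_q,S'),\ q<m,\\
(1,\ \lc) & \textrm{if } (u_i,a_i)=(o_q,S''),\ q<m,\\
(1,\ \ld) & \textrm{otherwise.}
\end{cases}\]
For $i\ne i'$ the word $g_i^{-1}\lz^{i'-i}g_{i'}$ is reduced and nonempty,
and it contains neither $\lc$ nor $\ld$. So the right marks are separated. By
(\ref{eq:gamma}), the $i$-th right interval lies in
\[\gamma_0^i\cdot\Omega_0=\Big[\frac1{12i+1},\frac1{12i-1}\Big].\]
So this set of rules is decreasing. The loops $(o_q,\sB')$ with $q$ stopping,
and their rules, will be called \emph{stopping}.

Let $\omega$ be a readable word. List in order its syllables which use a
loop. Let $i_1,i_2,\ldots$ be the numbers of these loops and $k_1,k_2,\ldots$
the exponents. We have $i_s\ne i_{s+1}$, since a nonempty reduced path in a
tree is not closed and adjacent syllables have distinct letters. Therefore
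\begin{equation}\label{eq:psi}
\psi(\omega)=\big(\lz^{i_1}g_{i_1}b_{i_1}^{-k_1}g_{i_1}^{-1}\big)
\big(\lz^{i_2-i_1}g_{i_2}b_{i_2}^{-k_2}g_{i_2}^{-1}\big)\cdots
\end{equation}
is a word as it stands, with no cancellation. The map $\psi$ sends prefixes
to prefixes.

\begin{lem}\label{lem:run}
For every $n\ge1$ there is an infinite readable word $\omega$, in which
infinitely many syllables use loops, such that
\[\omega=\kappa(\sA)^n\,\psi(\omega).\]
It uses a stopping loop if and only if $n\in\HH$.
\end{lem}

\begin{proof}
Say that a finite word \emph{represents} a string $Y$ if the following holds.
When we erase its syllables in $\lz$ and $\ld$, without any further
reduction, we obtain a concatenation of blocks
\[\kappa(Z)\qquad\textrm{or}\qquad\kappa(Z)\,\lc\,\kappa(Z)^{-1}\lc^{-1},\]
and the strings $Z$, which may be empty, concatenate to $Y$.

Such a word is readable. Indeed, $\lz$ and $\ld$ give loops at every vertex.
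A part $\kappa(Z)$ moves among the $o_q$ exactly as the machine moves among
its states while reading $Z$. A part $\lc\,\kappa(Z)^{-1}\lc^{-1}$ goes from
$o_q$ to $o_q\lc$, uses only loops there, and comes back.

The only syllables which use a loop with $b_i=\lc$ are the syllables
$S'^{-1}$ and $S''$ of the parts $\kappa(Z)$. If $S$ is read in the state $q$,
their contribution to (\ref{eq:psi}) is, apart from powers of $\lz$,
\[\kappa(\out(q,S))\ \lc\ \kappa(\out(q,S))^{-1}\ \lc^{-1}.\]
All other loops contribute only powers of $\lz$ and $\ld$. So the image of
our word under $\psi$ represents the output of the machine on $Y$. We also
see that the word uses a stopping loop if and only if the machine, while
reading $Y$, meets $\sB$ in a stopping state.

Put $\omega_0=\kappa(\sA)^n$ and $\omega_{k+1}=\kappa(\sA)^n\psi(\omega_k)$.
By induction, $\omega_k$ represents $Y_0\cdots Y_k$ and is a prefix of
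$\omega_{k+1}$. Each syllable of $\omega_k$ which uses a loop produces a
syllable in $\lz$, and $\kappa(\sA)$ uses loops. So the number of syllables
which use loops increases strictly with $k$. Let $\omega$ be the union of the
$\omega_k$. The last assertion follows from (\ref{eq:stop}).
\end{proof}

\subsection{Proof of Theorem \ref{theo:machine}}

We take the reflection datum attached by Proposition \ref{prop:rules} to the
rules which are \emph{not} stopping.

The word $\kappa(\sA)$ begins with the letter $\sA'$ and ends with $\lt_0$.
Let $\Theta$ be its matrix, up to a sign. The affine function
$j(\Theta,\cdot)$ vanishes at $\Theta^{-1}\cdot\infty\in I_{\lt_0}$. Since
$\lz<\sA'<\lt_0$, we can choose the sign so that this function is positive
on $I_\lz$ and on $I_{\sA'}$. The matrix $\Theta$ maps both intervals into
$I_{\sA'}$. In particular it has a fixed point $x_0\in I_{\sA'}$. The
corresponding eigenvalue is $j(\Theta,x_0)\ge11$, so $\tr\,\Theta>2$.

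Fix $n$, let $\omega$ be the word of Lemma \ref{lem:run}, and put
$x=[\omega]$ and $y=[\psi(\omega)]$. Then $y$ is irrational, $y\in I_\lz$ and
$x=\Theta^n\cdot y$. By the choice of the sign,
\[j(\Theta^n,y)=\prod_{k=0}^{n-1}j(\Theta,\Theta^k\cdot y)>0.\]
By (\ref{eq:equiv}), $\Theta^n\pi(y,y)$ is thus a positive multiple of
$\pi(x,y)$. It is enough to prove (1) and (2) for $\pi(x,y)$.

Let $i_s$ and $k_s$ be as in (\ref{eq:psi}). Let $\alpha_i$ and $\beta_i$ be
the matrices attached to the $i$-th rule in Proposition \ref{prop:rules}(2).
Put
\[\alpha^{(s)}=\alpha_{i_1}^{k_1}\cdots\alpha_{i_{s-1}}^{k_{s-1}},\qquad
\beta^{(s)}=\beta_{i_1}^{k_1}\cdots\beta_{i_{s-1}}^{k_{s-1}},\qquad
w_s(p)=\alpha^{(s)}p\,(\beta^{(s)})^{-1}.\]
These products telescope. The prefix of $\omega$ which precedes the syllable
$a_{i_s}^{k_s}$ acts as $\alpha^{(s)}u_{i_s}$. The prefix of $\psi(\omega)$
which precedes the syllable $b_{i_s}^{-k_s}$ acts as $\beta^{(s)}u'_{i_s}$.
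Let $B_s$ be the image of the box of the rule $i_s$ under
$(\alpha^{(s)},\beta^{(s)})$. By Lemma \ref{lem:words}, the sets $B_s$ are
rectangles in $\R^2$ which contain $(x,y)$, and their diameters tend to $0$.

(1) Let $n\in\HH$, and let $s$ be the first index such that the rule $i_s$ is
stopping. Then $w_s\in W$. Write
$(x,y)=(\alpha^{(s)}\cdot x',\beta^{(s)}\cdot y')$, with $(x',y')$ in the box
of the rule $i_s$. This rule does not belong to our datum. By Proposition
\ref{prop:rules}(3), applied to the set of all rules, every form $c_i$ of the
datum is positive at $\pi(x',y')$. As $\lambda(\pi(x',y'))=1$, this point is
interior to $\CC$. By (\ref{eq:equiv}), its image under $w_s$ is a multiple
of $\pi(x,y)$. The factor is positive by Lemma \ref{lem:ascent}. So
$\pi(x,y)$ is interior to $w_s\CC$.

(2) Let $n\notin\HH$. Then all the rules $i_s$ belong to the datum, and all
the $w_s$ lie in $W$. The image under $w_s$ of the cusp vector of the rule
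$i_s$ is a cusp vector. It is a multiple of $\pi(x_s,y_s)$ for some
$(x_s,y_s)\in B_s$, and the factor is again positive by Lemma
\ref{lem:ascent}. Finally, $\pi(x_s,y_s)$ tends to $\pi(x,y)$. \qed

\section{The existence of a polynomial first integral is undecidable}

We can now prove our main result.

\begin{theo}\label{theo:main}
There exist integers $N$ and $d$, and two vector fields $\delta_0,\delta_1$
in $N$ variables, homogeneous of degree $d$, such that
\[\TT=\{t\in\Q \mid \delta_0+t\delta_1
\textrm{ has a polynomial first integral}\}\]
is a complete recursively enumerable set. In particular, no algorithm decides
whether a given rational number lies in $\TT$.
\end{theo}

\subsection{A second reflection datum}

Let $V$ and $\Theta$ be as in Theorem \ref{theo:machine}. Let $V'\subset V$
be the space of matrices of trace zero. It has the basis
\[e_0=\pi(0,0),\qquad e_1=\pi(1,1),\qquad
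e_\infty=\begin{pmatrix}0&-1\\0&0\end{pmatrix}.\]
We equip $V'$ with the form $-\la\ ,\ \ra$, and with the linear form
$\lambda'$ which equals $1$ on this basis. For the form $-\la\ ,\ \ra$, the
basis vectors are isotropic and their mutual products are $-\frac12$. Hence
the vectors
\[v'_1=e_0+e_1-e_\infty,\qquad v'_2=e_0-e_1+e_\infty,\qquad
v'_3=-e_0+e_1+e_\infty\]
form a reflection datum in which all $m_{ij}=1$. The forms $c'_1,c'_2,c'_3$
are coordinates on $V'$.

\begin{lem}\label{lem:farey}
Up to positive factors, the cusp vectors of $V'$ are $e_\infty$ and the
matrices $\pi(y,y)$ with $y\in\Q$.
\end{lem}

\begin{proof}
The form has signature $(2,1)$. The rays through $e_\infty$ and the
$\pi(y,y)$, $y\in\R$, fill one half of its isotropic cone, and they are the
boundary points of the hyperbolic plane. The group $W'$ preserves this half.
It is generated by the reflections in the sides of the ideal triangle with
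vertices $0,1,\infty$, and the sums $v'_i+v'_j$ are $2e_0$, $2e_1$ and
$2e_\infty$. The images of the triangle form the Farey tessellation, whose
set of vertices is $\Q\cup\{\infty\}$.
\end{proof}

Apply Theorem \ref{theo:ring} to $V$ and $V'$, and keep its notation. For
$t\in\Q$ consider the subspace
\[\Lambda_t=\{D((\Theta-t)S,\,S) \mid S\in V'\}\subset\Gamma\otimes\Q.\]
Define integers by $a_0=0$, $a_1=1$ and $a_{n+1}=(\tr\,\Theta)a_n-a_{n-1}$.
They are positive for $n\ge1$. By the Cayley--Hamilton theorem,
\[\Theta^n=a_n(\Theta-t_n),\qquad\textrm{where } t_n=a_{n-1}/a_n.\]

\begin{prop}\label{prop:key}
Let $n\ge1$. There is a nonzero $g\in\Gamma\cap\Lambda_{t_n}$ with $R_g\ne0$
if and only if $n\in\HH$.
\end{prop}

\begin{proof}
Let $y$ be the irrational number given by Theorem \ref{theo:machine}.

Suppose that $n\in\HH$. Choose a rational number $y'$ close to $y$ and put
$S=\pi(y',y')$. Then $(\Theta-t_n)S\in W\CC$, and $S\in W'\CC'$ by Lemma
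\ref{lem:farey}. By Theorem \ref{theo:ring}(3), a positive multiple $g$ of
$D((\Theta-t_n)S,S)$ satisfies $R_g\ne0$. It is nonzero because $S\ne0$.

Suppose that $n\notin\HH$, and that $g=D((\Theta-t_n)S,S)$ lies in $\Gamma$
and satisfies $R_g\ne0$. Consider the function
\[h(\eta)=\la S,\pi(\eta,\eta)\ra.\]
It is a polynomial of degree at most $2$ with rational coefficients. By
Theorem \ref{theo:ring}(4) for $V'$ and Lemma \ref{lem:farey}, it is
nonnegative on $\Q$, hence on $\R$. By Theorem \ref{theo:ring}(4) for $V$ and
Theorem \ref{theo:machine}(2),
\[h(y)=\la\Theta^nS,\Theta^n\pi(y,y)\ra\le0.\]
So $h$ has a double zero at the irrational point $y$, which forces $h=0$. The
matrices $\pi(\eta,\eta)$ span $V'$, on which the form is nondegenerate.
Hence $S=0$ and $g=0$.
\end{proof}

\subsection{Back to vector fields}

The next lemma is a special case of the Kolchin--Ostrowski theorem
\cite{kolchin}. We include its short proof.

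\begin{lem}\label{lem:diag}
Let $\pd$ be the derivation of the field $\Q(\tau,z_1,\ldots,z_s)$ such that
$\pd\tau=1$ and $\pd z_i=h_iz_i$, where $h_i\in\Q[\tau]$. Its field of
constants is generated by the monomials $z^\nu$, $\nu\in\Z^s$, for which
$\sum\nu_ih_i=0$.
\end{lem}

\begin{proof}
These monomials are constants. Let $A/B$ be a nonzero constant, with $A$ and
$B$ coprime in $\Q[\tau,z]$. Then $\pd A=hA$ and $\pd B=hB$ for some
polynomial $h$. Since $\pd$ does not raise the degree in $z$, we have
$h\in\Q[\tau]$. Let $a(\tau)z^\nu$ be a nonzero term of $A$ or $B$. Then
$da/d\tau=(h-\sum\nu_ih_i)a$. Comparing degrees, we find that $a\in\Q$ and
$\sum\nu_ih_i=h$. It remains to divide $A$ and $B$ by one of these monomials.
\end{proof}

By Theorem \ref{theo:ring}(2) there is a linear map
$S:\Gamma\otimes\Q\to V'$ such that $S(D(p,p'))=p'$. Put
\[\varphi_t(g)=g-D\big((\Theta-t)S(g),\,S(g)\big).\]
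This endomorphism of $\Gamma\otimes\Q$ is an affine function of $t$, and its
kernel is $\Lambda_t$. We identify its target $\Q^\rho$ with the space of
polynomials in $\tau$ of degree less than $\rho$.

Add two variables $y_0$ and $y_0'$ to $P$. Call the resulting ring $\Q[x]$,
its number of variables $N$, and its fraction field $K$. Put $\tau=y_0'/y_0$.
Then
\[K=\Q(\tau,f_1,\ldots,f_l,y_0,y_1,\ldots,y_k),\]
and these generators are algebraically independent. Let $\deg f_i\in\Gamma$
be the degree of $f_i$. We define a derivation $\pd_t$ of $K$ by
\begin{equation}\label{eq:system}
\pd_t\tau=1,\qquad \pd_tf_i=\varphi_t(\deg f_i)\,f_i,\qquad
\pd_ty_j=\tau^{\rho+j}y_j\quad(0\le j\le k),
\end{equation}
and we call $K_t$ its field of constants. The system (\ref{eq:system}) is
solved by exponentials of polynomials in $\tau$.

\begin{lem}\label{lem:constants}
The field $K_t$ is generated by the monomials $f^\nu$, $\nu\in\Z^l$, whose
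degree lies in $\Lambda_t$. Moreover
\[K_t\cap\Q[x]=\bigoplus_{g\in\Gamma\cap\Lambda_t}R_g.\]
\end{lem}

\begin{proof}
The powers $\tau^{\rho+j}$ are linearly independent modulo the polynomials of
degree less than $\rho$. So the first statement follows from Lemma
\ref{lem:diag}. It implies that $K_t\cap\Q[x]$ is contained in
$\Q(f)\cap\Q[x]=R$.

There is a derivation $P\to K$ which multiplies each homogeneous element of
degree $g$ by $\varphi_t(g)$. It agrees with $\pd_t$ on the $f_i$, hence on
$R$. So if $F=\sum F_g$ with $F_g\in R_g$, then
$\pd_tF=\sum\varphi_t(g)F_g$. Since $\tau$ is transcendental over $P$, this
vanishes if and only if $F_g=0$ for all $g\notin\Lambda_t$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

The functions $f_i$ and $y_j$ are homogeneous for the total degree, and
$\tau$ is homogeneous of degree $0$. So $\pd_t$ commutes with the homotheties
$x\mapsto cx$. It follows that each $\pd_tx_i$ is a homogeneous rational
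function of degree $1$. It is also an affine function of $t$. Let $\Delta$ be
a homogeneous common denominator of the functions $\pd_tx_i$ for $t=0$ and
$t=1$. Then
\[\Delta\,\pd_t=\delta_0+t\delta_1,\]
where $\delta_0$ and $\delta_1$ are homogeneous vector fields of degree
$d=\deg\Delta+1$.

By Lemma \ref{lem:constants} and the equality $R_0=\Q$, we have $t\in\TT$ if
and only if $R_g\ne0$ for some nonzero $g\in\Gamma\cap\Lambda_t$. Proposition
\ref{prop:key} then gives
\[n\in\HH\iff t_n\in\TT.\]
The map $n\mapsto t_n$ is computable. The set $\TT$ is recursively
enumerable, since we can look for first integrals degree by degree. By
Theorem \ref{theo:conway}, it is complete. \qed

\section{Other problems with no algorithm}

We keep the notation of section 4, and we derive (B) to (E) from Theorem
\ref{theo:main}.

\subsection{Local first integrals and degree bounds}

\begin{cor}\label{cor:formal}
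\
\begin{itemize}
\item[(1)] No algorithm decides, given $t\in\Q$, whether $\delta_0+t\delta_1$
has a first integral in $\C\{x\}$. The same holds for $\C[[x]]$.
\item[(2)] There is no computable function $B:\Q\to\N$ such that, for all
$t\in\TT$, the vector field $\delta_0+t\delta_1$ has a polynomial first
integral of degree at most $B(t)$.
\end{itemize}
\end{cor}

\begin{proof}
A homogeneous vector field which kills a power series kills each of its
homogeneous components. So both conditions in (1) are equivalent to
$t\in\TT$. With a function $B$ as in (2), we could decide whether $t\in\TT$
by solving one system of linear equations.
\end{proof}

\subsection{The algebraically integrable case}

By Lemma \ref{lem:diag}, the exponents of the monomials in $f$ and $y$ which
lie in $K_t$ form a saturated sublattice of $\Z^{N-1}$. Given $t$, we can
compute a basis of it and complete this to a basis of $\Z^{N-1}$. Together
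with $\tau$, this yields explicit birational coordinates $(\eta,\zeta)$ such
that
\begin{equation}\label{eq:coords}
K_t=\Q(\eta_1,\ldots,\eta_{N-s}),\qquad K=K_t(\zeta_1,\ldots,\zeta_s),\qquad
s\ge1.
\end{equation}

\begin{cor}\label{cor:integrable}
No algorithm decides whether a vector field in $N$ variables has a polynomial
first integral, even if $N-1$ algebraically independent rational first
integrals are supplied with it.
\end{cor}

\begin{proof}
Given $t$, regard the $x_i$ as rational functions of $\zeta$ over $K_t$.
Compute a point $c\in\Q^s$ at which all of them are regular. Consider the
$K_t$-linear derivation
\[\pd=\sum_j(\zeta_j-c_j)\,\pd/\pd\zeta_j.\]
It kills the $\eta_i$ and the ratios $(\zeta_j-c_j)/(\zeta_1-c_1)$ for
$j\ge2$. These are $N-1$ independent functions. Let $F\in\Q[x]$ satisfy
$\pd F=0$. It has a Taylor expansion in $K_t[[\zeta-c]]$, and $\pd$ multiplies
the component of degree $i$ by $i$. Hence $F\in K_t$. After clearing
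denominators, $\pd$ becomes a vector field which has a polynomial first
integral if and only if $t\in\TT$.
\end{proof}

\subsection{Separated variables and intersections of subalgebras}

Let $\zeta'_1,\ldots,\zeta'_s$ be new variables. Let $\theta:K\to K(\zeta')$
be the embedding which fixes $K_t$ and sends $\zeta_j$ to $\zeta'_j$. By
(\ref{eq:coords}) we have $K\cap\theta(K)=K_t$. So for $F,G\in\Q[x]$,
\begin{equation}\label{eq:theta}
F=\theta(G)\iff F=G\in K_t.
\end{equation}
The rational functions $\theta(x_i)\in\Q(x,\zeta')$ can be computed from $t$.

\begin{cor}\label{cor:separate}
Let $x'$ be a second set of $N$ variables. No algorithm decides whether a
prime ideal of $\Q[x,x']$, given by generators, contains a nonzero polynomial
of the form $F(x)-G(x')$.
\end{cor}

\begin{proof}
Let $I_t$ be the kernel of the map $\Q[x,x']\to K(\zeta')$ which sends $x_i$
to $x_i$ and $x_i'$ to $\theta(x_i)$. It is a prime ideal, and its generators
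are computed by elimination. By (\ref{eq:theta}), it contains a nonzero
polynomial $F(x)-G(x')$ if and only if $t\in\TT$.
\end{proof}

\begin{cor}\label{cor:intersect}
No algorithm decides whether two subalgebras of a polynomial ring over $\Q$,
given by finitely many generators, have a nonconstant element in common.
\end{cor}

\begin{proof}
Let $h\in\Q[x,\zeta']$ be a common denominator of the $\theta(x_i)$, and let
$u$ be one more variable. In $\Q[x,\zeta',u]$ consider the subalgebras
\[A=\Q[uhx_1,\ldots,uhx_N],\qquad
A'=\Q[uh\,\theta(x_1),\ldots,uh\,\theta(x_N)].\]
Both are graded by the degree in $u$, and so is $A\cap A'$. The elements of
degree $i$ of $A\cap A'$ are the products $(uh)^iF$, where $F=\theta(G)$ for
two forms $F,G\in\Q[x]$ of degree $i$. If $t\in\TT$, there is a homogeneous
first integral. So by (\ref{eq:theta}) we have $A\cap A'\ne\Q$ if and only if
$t\in\TT$.
\end{proof}

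\begin{rem}\rm
The pencil can be computed from Conway's list, but its dimension $N$ is very
large, and our proof gives no information in small dimension. Nor does it
apply to the existence of a \emph{rational} first integral: in our pencil
these are all given by Lemma \ref{lem:constants}.
\end{rem}

\end{document}
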